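# Heat flow and the conjugation method: invariant measures of symplectomorphisms and contactomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed connected symplectic manifold with a nontrivial symplectic circle action carries a weakly mixing symplectomorphism whose only ergodic measures are the volume and the Dirac masses at the fixed points of the action. If the action is free off its fixed set, the rotation number can be any Liouville number. For locally free symplectic or contact actions, we also realize every metrizable Choquet simplex as the set of invariant measures of a minimal symplectomorphism or contactomorphism.

## 1. Introduction

Throughout, $M$ is a closed connected manifold and $R=(R_t)$ is a smooth effective action of $\mathbb T=\mathbb R/\mathbb Z$. A nontrivial action becomes effective after dividing by its kernel. Diffeomorphism groups carry the $C^\infty$ topology, and invariant measures are probabilities.

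### Previous results

Using the Anosov–Katok method [AK], Fathi and Herman [FH] constructed strictly ergodic diffeomorphisms when $R$ is locally free. Hernández-Corbato and Presas [HP] proved that a locally free symplectic action yields a **minimal** symplectomorphism, and that a locally free contact action yields a strictly ergodic contactomorphism. They note that their route to unique ergodicity is unavailable in the symplectic case.

The strongest related results that I know are the following.

* Fayad and Katok [FK1] constructed area-preserving maps of the sphere, disc and annulus with exactly three ergodic measures. Delaporte [De] recently obtained analytic examples on these surfaces.
* Le Roux and Seyfaddini [LS] proved that a **toric** manifold with $\ell$ torus-fixed points has a Hamiltonian diffeomorphism with exactly $\ell+1$ ergodic measures. For a general Hamiltonian circle action with isolated fixed points they obtain transitivity, and they leave open whether the toric assumption is necessary.
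* For a prescribed Liouville rotation number, Fayad and Saprykina [FS] obtained weak mixing, and Fayad, Saprykina and Windsor [FSW] obtained unique ergodicity on tori. Both results are in the volume-preserving category.
* Windsor [Wi] constructed minimal diffeomorphisms with a prescribed number of ergodic measures. Arbitrary metrizable Choquet simplices were realized by minimal subshifts [Do], and on minimal Cantor subsets of diffeomorphisms [LT].

### New results

Suppose $R$ preserves a symplectic form $\omega$, and let $\mu$ be the normalized volume. For an integer $\kappa\ge1$, put
$$M_\kappa=\{x:\text{ the stabilizer of }x\text{ is finite of order dividing }\kappa\},\qquad \Sigma_\kappa=M\setminus M_\kappa .$$
Only finitely many stabilizer groups occur, so $\Sigma_\kappa$ is a finite union of closed symplectic submanifolds of codimension at least two. Hence $M_\kappa$ is open, connected and of full measure. Let $\kappa_R$ be the least common multiple of the orders of the finite stabilizers. Then $\Sigma_{\kappa_R}=\mathrm{Fix}(R)$.

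Let $\mathcal L_\kappa$ be the set of irrational $\alpha$ for which there are integers $p_j$ and $q_j\to\infty$ with
$$\gcd(q_j,\kappa)=1,\qquad |\alpha-p_j/q_j|<q_j^{-j}.$$
This set is residual, and $\mathcal L_1$ is the set of all Liouville numbers. Let $G$ be the group of Hamiltonian diffeomorphisms generated by Hamiltonians compactly supported in $M_\kappa$, and put
$$\mathcal A_{\alpha,\kappa}=\overline{\{HR_\alpha H^{-1}:H\in G\}}\subset \mathrm{Symp}_0(M,\omega).$$
Every element of this set equals $R_\alpha$ on $\Sigma_\kappa$.

**Theorem A.** *Let $\kappa\geq1$ and $\alpha\in\mathcal L_\kappa$. For $f$ in a residual subset of $\mathcal A_{\alpha,\kappa}$, the system $(f,\mu)$ is weakly mixing, and every ergodic measure of $f$ other than $\mu$ is supported on $\Sigma_\kappa$.*

Taking $\kappa=\kappa_R$ gives the following.

**Corollary.**

1. *If $R$ is locally free, then $\mathrm{Symp}_0(M,\omega)$ contains strictly ergodic, weakly mixing maps, arbitrarily close to the identity.*
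2. *If $R$ is Hamiltonian with exactly $\ell<\infty$ fixed points, then $M$ has a weakly mixing Hamiltonian diffeomorphism with exactly $\ell+1$ ergodic measures.*

In (2) we use that $\mathrm{Ham}(M,\omega)$ is closed [On]. Part (1) strengthens the symplectic theorem of [HP]. Part (2) removes the toric assumption of [LS] and adds weak mixing. It applies, for example, to all complex Grassmannians and flag manifolds.

If $R$ is free off its fixed set, then $\kappa_R=1$ and every Liouville $\alpha$ is allowed. This is sharp on $S^2$, because a Diophantine elliptic fixed point is surrounded by invariant circles [FKr].

**Theorem B.** *Let $R$ be locally free and let $K$ be a nonempty compact metrizable Choquet simplex. Let $\mathcal A$ be either*

* *$\mathcal A_{\alpha,\kappa_R}$, where $R$ is symplectic and $\alpha\in\mathcal L_{\kappa_R}$; or*
* *the closure of $\{HR_\beta H^{-1}:H\in\mathrm{Cont}_0(M,\xi),\ \beta\in\mathbb T\}$, where $R$ preserves a contact structure $\xi$ and $\dim M\ge3$.*

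*Then the minimal maps whose set of invariant measures is affinely homeomorphic to $K$ are dense in $\mathcal A$.*

The contact theorem of [HP] is the case where $K$ is a point.

### Method

A rapidly oscillating Hamiltonian acts on orbit averages like one step of a random walk. Iterating such steps, we show that conjugations can imitate heat operators, uniformly over all orbits. This replaces the symplectic folding of [HP] and the global action–angle coordinates of [LS]. Averaging operators appear in Polterovich's work on Hamiltonian loops [Po]. The idea of spreading equidistribution over several successive conjugations appears in [FK2].

## 2. Preliminaries

In Sections 2–4, $R$ is symplectic, and $\kappa$ and $\alpha\in\mathcal L_\kappa$ are fixed. In symplectic arguments, $q\to\infty$ means along the sequence $(q_j)$.

### Realizable operators

Write $e(t)=\exp(2\pi\sqrt{-1}\,t)$, and let $\|\cdot\|$ be the sup norm on the complex space $C(M)$. Define
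$$\Pi_mu=\int_{\mathbb T}e(-mt)\,u\circ R_t\,dt,\qquad \|u\|_*=\sup_{m\in\mathbb Z}\|\Pi_mu\|\le\|u\|.$$
We say that $u$ has *weight* $m$ if $u=\Pi_mu$. By Fejér's theorem, the smooth functions that have a weight span a dense subspace of $C(M)$.

**Definition.** A linear contraction $T$ of $C(M)$ commuting with $R$ is *realizable* if the following holds. For every finite $\mathcal F\subset C(M)$, every $\delta>0$ and every open neighbourhood $\mathcal N$ of $R_\alpha$, there is $h\in G$ with
$$hR_\alpha h^{-1}\in\mathcal N,\qquad \|u\circ h-Tu\|_*<\delta\quad(u\in\mathcal F).$$

The operator $u\mapsto u\circ h-Tu$ has norm at most $2$. So it suffices to test smooth functions that have a weight, and the property then holds for all compact $\mathcal F$. Given $H\in G$, apply the definition to the functions $u\circ H$ and put $H'=Hh$. We obtain $H'\in G$ with
$$H'R_\alpha H'^{-1}\text{ arbitrarily close to }HR_\alpha H^{-1},\qquad \|u\circ H'-T(u\circ H)\|_*<\delta\quad(u\in\mathcal F).\tag{1}$$

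**Lemma 1.** *Products and strong limits of realizable operators are realizable.*

*Proof.* The claim for limits is immediate. For $T_2T_1$, choose $H$ by the definition for $T_1$, and then $H'$ by (1) for $T_2$. Since $T_2$ commutes with each $\Pi_m$, it contracts $\|\cdot\|_*$. Therefore
$$\|u\circ H'-T_2T_1u\|_*\le\|u\circ H'-T_2(u\circ H)\|_*+\|u\circ H-T_1u\|_*<2\delta.\qquad\square$$

**Lemma 2.** *Suppose $g_q$ commutes with $R_{1/q}$ and, for each $r$, the $C^r$ norms of $g_q^{\pm1}$ are polynomially bounded in $q$. Then $g_qR_\alpha g_q^{-1}\to R_\alpha$.*

*Proof.* The path $t\mapsto g_qR_tg_q^{-1}$ is Lipschitz in $C^r$, with a constant polynomially bounded in $q$. At $t=p/q$ it equals $R_{p/q}$. Now use $|\alpha-p_j/q_j|<q_j^{-j}$. $\square$

### Heat semigroups

Let $L=-\sum_i Z_i^*Z_i$, where the $Z_i$ are finitely many smooth real vector fields and adjoints are taken in $L^2(\mu)$. For smooth $u$, the equation $\partial_tu_t=Lu_t$ with $u_0=u$ has a unique smooth solution on $[0,\infty)\times M$. It is the expectation of $u$ along a diffusion [IW, Ch. V, §3]. No ellipticity is needed for this.

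Thus $e^{tL}$ is a positive contraction semigroup on $C(M)$ that fixes constants. Integration by parts shows that it extends to a self-adjoint contraction semigroup on $L^2$ preserving integrals. By uniqueness, it commutes with $R$ if $L$ does.

If $L=L_1+\dots+L_r$ is a sum of such operators, Trotter's formula holds strongly on $C(M)$:
$$e^{tL}=\lim_{N\to\infty}\big(e^{tL_1/N}\cdots e^{tL_r/N}\big)^N.\tag{2}$$
Indeed, $e^{sL_1}\cdots e^{sL_r}w=e^{sL}w+O(s^2\|w\|_{C^4})$, and one telescopes along a smooth solution.

Suppose now that the $Z_i$ span $TM$ on an open set $\Omega$ and vanish outside it. Then:

* **(H1)** $e^{tL}u=u$ outside $\Omega$.
* **(H2)** For $t>0$ and compact $Q\subset\Omega$, we have $\sup_Q|e^{tL}u|\le C_{t,Q}\|u\|_{L^2}$.
* **(H3)** If $\Omega$ is connected, then $e^{tL}u$ converges in $L^2$ as $t\to\infty$. The limit equals $u$ outside $\Omega$, and on $\Omega$ it equals the mean of $u$ over $\Omega$.

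Property (H1) holds because $Lw$ vanishes outside $\Omega$ for every smooth $w$. Property (H2) is the interior estimate for parabolic equations.

For (H3), we may take $u$ smooth. The limit $u_\infty$ exists by the spectral theorem. Since $\int_0^\infty\sum_i\|Z_iu_t\|_{L^2}^2\,dt<\infty$, we have $Z_iu_\infty=0$ as distributions. So $u_\infty$ is constant on $\Omega$, and (H1) together with conservation of the integral identifies the constant.

## 3. Heat operators are realizable

Let $\dim M=2n$, and consider an orbit in $M_\kappa$ whose stabilizer has order $k$. The orbit is isotropic. The equivariant isotropic neighbourhood theorem [GS] gives a ball $D\subset\mathbb R\times\mathbb C^{n-1}$ about $0$ and a $k$-fold covering
$$\pi:\mathbb T\times D\to U\subset M_\kappa$$
of a neighbourhood of the orbit, with the following properties in the coordinates $(\theta,I,z)$:

* $\pi^*\omega=d\theta\wedge dI+\omega_{\mathbb C^{n-1}}$;
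* $R$ lifts to translation in $\theta$;
* the deck group is generated by $\sigma(\theta,I,z)=(\theta+1/k,I,\rho z)$, with $\rho$ unitary.

Choose $a\in C_c^\infty(D)$ that is positive on a smaller concentric open ball $D'$ and zero elsewhere. Call $\pi(\mathbb T\times D')$ a *tube*. Every orbit in $M_\kappa$ lies in arbitrarily thin tubes.

Let $\lambda=\theta+\lambda_0(z)$, with $\lambda_0$ real linear. This is a circle-valued function. With the convention $\iota_{X_F}\omega=dF$, its Hamiltonian vector field is the constant field $Y=-\partial_I+X_{\lambda_0}$. The functions $\theta$ and $\lambda$ Poisson commute. Define the *elementary operator*
$$Lu=\pi_*\big(Y(a^2\,Y\tilde u)\big),\qquad \tilde u=u\circ\pi,$$
where $\pi_*$ sums over preimages and extends by zero.

This operator commutes with $R$ and has the form $-\sum Z_i^*Z_i$. To see the latter, choose smooth functions $\chi_i$ with $\sum\chi_i^2=1$ on $\mathbb T\times\operatorname{supp}a$, each compactly supported in an open set where $\pi$ is injective, and put $Z_i=\pi_*(\chi_iaY)$.

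**Lemma 3.** *Let $L$ be elementary. For $0<\varepsilon\le1$ and $q$ coprime to $\kappa$, there is $g=g_{\varepsilon,q}\in G$ commuting with $R_{1/q}$ such that:*

1. *the $C^r$ norms of $g^{\pm1}$ are $O(q^{2r})$;*
2. *$\|u\circ g-u\|\le C\varepsilon\|u\|_{C^1}$ for smooth $u$;*
3. *for smooth $u$ of weight $m$,*
$$\limsup_{q\to\infty}\|\Pi_m(u\circ g)-u-\varepsilon^2Lu\|\le C\varepsilon^3\|u\|_{C^3}.$$

*The constant $C$ is independent of $\varepsilon$, $q$ and $u$.*

*Proof.* Let $c(\varphi)=\sin2\pi\varphi$. Choose a real $b\in C^\infty(\mathbb T)$ supported in $(0,1/k)$ and normalized by $\int b^2\int c'^2=2$. Put
$$F=q^{-2}\,a(I,z)\,b(q\theta)\,c(q^2\lambda).$$
This function is invariant under $\theta\mapsto\theta+1/q$.

Since $\gcd(q,k)=1$, the functions $b(q\theta+qj/k)$, $0\le j<k$, have disjoint supports. Hence so do the functions $F\circ\sigma^j$. Let $\psi$ and $g$ be the time-$\varepsilon$ maps of $F$ and $\pi_*F$, respectively. Then $g\in G$ commutes with $R_{1/q}$. It lifts to the product of the disjointly supported maps $\sigma^j\psi\sigma^{-j}$, so
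$$u\circ g-u=\pi_*(\tilde u\circ\psi-\tilde u).\tag{3}$$

Write $x=(\theta,I,z)$, $s=q\theta$, $\varphi=q^2\lambda$ and $\eta=1/q$. Because $\theta$ and $\lambda$ Poisson commute, along the flow of $F$ we have
$$\begin{aligned}
\dot x&=a\,b(s)c'(\varphi)\,Y+\eta\,a\,b'(s)c(\varphi)\,X_\theta+\eta^2b(s)c(\varphi)\,X_a,\\
\dot s&=\eta\,b(s)c(\varphi)\,d\theta(X_a),\\
\dot\varphi&=-b(s)c(\varphi)\,Ya.
\end{aligned}$$
Now regard $s$ and $\varphi$ as independent variables. These equations define a vector field $V_\eta$ on $(\mathbb T\times D)\times\mathbb T^2$. It is smooth in $\eta\in[0,1]$, supported in a fixed compact set, and invariant under translation of $\theta$. If $\Phi_\eta^t$ is its flow, then
$$\psi^{\pm1}(x)=\mathrm{pr}_x\,\Phi_{1/q}^{\pm\varepsilon}\big(x,q\theta,q^2\lambda(x)\big).$$
For $|t|\le1$, the maps $\Phi^t_\eta$ are uniformly bounded in each $C^r$, and $\dot x$ is uniformly bounded. This proves assertions 1 and 2.

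Let $u$ have weight $m$, and put $W_\eta=\tilde u\circ\mathrm{pr}_x\circ\Phi^\varepsilon_\eta$. Translation invariance gives
$$\Pi_m(\tilde u\circ\psi)(x)=\int_0^1W_{1/q}\big(x,\ q\theta+qt,\ q^2\lambda(x)+q^2t\big)\,dt.$$
Any fixed nontrivial character of $\mathbb T^2$ integrates to zero over all translates of the curve $t\mapsto(qt,q^2t)$ once $q$ is large. The integral above therefore converges, uniformly in $x$, to $\iint W_0(x,s,\varphi)\,ds\,d\varphi$.

By Taylor's formula,
$$W_0=\tilde u+\varepsilon V_0\tilde u+\tfrac12\varepsilon^2V_0^2\tilde u+O(\varepsilon^3\|u\|_{C^3}),$$
where
$$V_0\tilde u=b\,c'\,aY\tilde u,\qquad V_0^2\tilde u=b^2\big(c'^2\,aY(aY\tilde u)-cc''\,(Ya)\,aY\tilde u\big).$$
The mean of $V_0\tilde u$ over $(s,\varphi)$ is zero. Since $-\int cc''=\int c'^2$, the mean of $V_0^2\tilde u$ is $2Y(a^2Y\tilde u)$. Assertion 3 now follows from (3). $\square$

**Proposition 4.** *If $L$ is elementary and $t>0$, then $e^{tL}$ is realizable.*

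*Proof.* Fix $\mathcal N$ and a finite set $\mathcal F$ of smooth functions, each having a weight. Let $N$ be large and put $\varepsilon=\sqrt{t/N}$. Constants below are independent of $N$.

We construct $h_0=\mathrm{id}$ and $h_{i+1}=h_ig$ for $0\le i<N$. Here $g=g_{\varepsilon,q}$, and $q$ is chosen anew at each step, **after** $h_i$ is fixed. By Lemma 2, taking $q$ large keeps $h_{i+1}R_\alpha h_{i+1}^{-1}$ in $\mathcal N$.

For $u\in\mathcal F$ of weight $m$, let $u_i=e^{i\varepsilon^2L}u$. These functions have weight $m$ and are uniformly bounded in $C^4$. In particular, $u_{i+1}=u_i+\varepsilon^2Lu_i+O(\varepsilon^4)$. Define
$$A_i=\|\Pi_m(u\circ h_i)-u_i\|,\qquad B_i=\sup_{l\ne m}\|\Pi_l(u\circ h_i)\|,$$
so that $A_0=B_0=0$.

Approximate $u\circ h_i$ within $\varepsilon^3$ by a sum $\sum_{|l|\le d}v_l$, where $v_l$ has weight $l$ and $d\ge|m|$. Then
$$\|v_m-u_i\|\le A_i+\varepsilon^3,\qquad \|v_l\|\le B_i+\varepsilon^3\quad(l\neq m).$$
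Take $q>2d$. Since $g$ commutes with $R_{1/q}$, we have $\Pi_j(v_l\circ g)=0$ unless $j\equiv l \pmod q$. So at most one $v_l$ contributes to any given $\Pi_j$. It follows that
$$\begin{aligned}
\|\Pi_j(u\circ h_{i+1})\|&\le B_i+2\varepsilon^3&&\text{if } j\not\equiv m \pmod q,\\
\|\Pi_j(u\circ h_{i+1})-\Pi_j(u_i\circ g)\|&\le A_i+2\varepsilon^3&&\text{if } j\equiv m\pmod q.
\end{aligned}$$

For $j\ne m$, Lemma 3(2) gives $\|\Pi_j(u_i\circ g)\|=\|\Pi_j(u_i\circ g-u_i)\|\le C\varepsilon$. For large $q$, Lemma 3(3) gives $\|\Pi_m(u_i\circ g)-u_{i+1}\|\le C\varepsilon^3$. One $q$ serves all $u\in\mathcal F$. After enlarging $C$, we get
$$A_{i+1}\le A_i+C\varepsilon^3,\qquad B_{i+1}\le\max(B_i,\,A_i+C\varepsilon)+2\varepsilon^3.$$
As $N\varepsilon^3=t\varepsilon$, both $A_N$ and $B_N$ are $O(\varepsilon)$. Hence $\|u\circ h_N-e^{tL}u\|_*=O(\varepsilon)$, which tends to zero as $N\to\infty$. $\square$

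**Proposition 5.** *Let $\Omega$ be a finite union of tubes. There is an operator $L_\Omega=-\sum Z_i^*Z_i$, whose fields span $TM$ on $\Omega$ and vanish elsewhere, such that every $e^{tL_\Omega}$ is realizable.*

*Proof.* In each tube, let $\lambda_0$ range over $0$ and a basis of the real linear forms. The resulting fields $Y$ span the $(I,z)$ directions. Precomposing $\pi$ with $(\theta,I,z)\mapsto(\theta+I,I,z)$ gives another chart of the same kind for the same tube. In that chart, $\lambda_0=0$ gives the field that reads $-\partial_I-\partial_\theta$ in the original chart. Together these fields span all directions.

Let $L_\Omega$ be the sum of the corresponding elementary operators over all the tubes. Apply Proposition 4, formula (2) and Lemma 1. $\square$

## 4. Proof of Theorem A

Let $\mathcal C$ be the space of continuous functions with compact support in $M_\kappa$ and zero $\mu$-mean. It is preserved by $G$.

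**Step 1. For $w\in\mathcal C$, there are realizable operators $T$ with $\|Tw\|$ arbitrarily small.**

Since $M_\kappa$ is connected, we can choose finite unions of tubes $\Omega$ and $\Omega'$ with $\Omega$ connected, $\operatorname{supp}w\subset\Omega$ and $\overline\Omega\subset\Omega'$. The functions $w_t=e^{tL_\Omega}w$ vanish outside $\Omega$ and are bounded by $\|w\|$. By (H3), they tend to $0$ in $L^2$.

Let $S=e^{L_{\Omega'}}$. Choose a continuous $\chi\ge0$ that equals $1$ on $\Omega$ and $0$ outside $\Omega'$. By positivity, $|Sw_t|\le\|w\|\,S\chi$. By (H1), for each $\delta>0$ the set $\{S\chi\ge\delta\}$ is a compact subset of $\Omega'$. On this set $Sw_t\to0$ uniformly, by (H2). Off it, $|Sw_t|\le\delta\|w\|$. Thus $\|Se^{tL_\Omega}w\|\to0$, and $Se^{tL_\Omega}$ is realizable.

**Step 2. The Baire argument.** Consider the Wiener–Wintner averages
$$\mathcal W(f,u)=\inf_{N\ge1}\ \sup_{s\in\mathbb T}\Big\|\frac1N\sum_{j=0}^{N-1}e(-js)\,u\circ f^j\Big\|.$$
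This quantity is upper semicontinuous in $f$ and $1$-Lipschitz in $u$. We claim that
$$\mathcal W(HR_\alpha H^{-1},u)=\mathcal W(R_\alpha,u\circ H)\le\|u\circ H\|_*.\tag{4}$$
The equality is clear. For the inequality we may assume that $u\circ H=\sum v_m$ is a finite sum, with $v_m$ of weight $m$. The average for $R_\alpha$ is then
$$\sum_m v_m\cdot\frac1N\sum_{j<N}e\big(j(m\alpha-s)\big).$$
Each coefficient has modulus at most $1$. The finitely many points $m\alpha\in\mathbb T$ are distinct, so all but at most one coefficient are $O(1/N)$, uniformly in $s$. This proves (4).

Let $u\in\mathcal C$ and $\delta>0$. For any $H\in G$, apply Step 1 to $u\circ H$, and then use (1) and (4). This shows that the open set $\{f:\mathcal W(f,u)<\delta\}$ is dense in $\mathcal A_{\alpha,\kappa}$. Since $\mathcal C$ is separable, a residual set of $f$ satisfies $\mathcal W(f,u)=0$ for all $u\in\mathcal C$.

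**Step 3. Conclusion.** Fix such an $f$. Taking $s=0$ shows that every invariant measure $\nu$ annihilates $\mathcal C$. So $\nu|_{M_\kappa}$ is a multiple of $\mu$. The set $M_\kappa$ is $f$-invariant, so an ergodic $\nu$ either equals $\mu$ or is supported on $\Sigma_\kappa$.

Suppose that $\phi\in L^2(\mu)$ satisfies $\phi\circ f=e(s)\phi$. Then $\langle e(-js)\,u\circ f^j,\phi\rangle=\langle u,\phi\rangle$ for all $j$. Averaging over $j$ gives $\langle u,\phi\rangle=0$ for all $u\in\mathcal C$. Since $\mathcal C$ is dense in the mean-zero subspace of $L^2$, the function $\phi$ is constant. Hence $f$ is weakly mixing. $\square$

## 5. Averaging over a partition

From now on we are in one of the two settings of Theorem B.

* In the symplectic case, $\kappa=\kappa_R$ and $M$ is itself a finite union of tubes. Put $S_\tau=e^{\tau L_M}$. A *model* is a map $HR_\alpha H^{-1}$ with $H\in G$.
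* In the contact case, let $\mu$ and $S_\tau$ be the normalized volume and the heat semigroup of an $R$-invariant Riemannian metric. A *model* is a map $HR_\beta H^{-1}$ with $H\in\mathrm{Cont}_0(M,\xi)$ and $\beta$ irrational.

In both cases, models are dense in $\mathcal A$. For $\tau>0$, the operator $S_\tau$ is positive, fixes constants, commutes with $R$ and is bounded from $L^2$ to $C(M)$. It tends strongly to the identity on $L^2$ as $\tau\to0$.

**Proposition 6.** *Let $E$ be the conditional expectation onto a finite partition $(P_i)$ of $M$ into $R$-invariant Borel sets of positive measure. Let $\tau,\delta>0$, and let $\mathcal F\subset C(M)$ be compact. Arbitrarily close to any model with conjugacy $H$, there is a model with conjugacy $H'$ such that*
$$\|\Pi_0(u\circ H')-S_\tau E(u\circ H)\|<\delta\qquad(u\in\mathcal F).$$

*Proof in the symplectic case, $\dim M\ge4$.* The space $M_1/\mathbb T$ of free orbits is a connected manifold of dimension at least $3$. In it, approximate the sets $P_i$ in measure by finite unions of closed balls, all pairwise disjoint. Join the balls belonging to the same $P_i$ by disjoint arcs that avoid the other balls.

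The preimages in $M$ are disjoint compact connected sets. Covering them by thin tubes gives disjoint connected finite unions of tubes $\Omega_i$, with $\mu(\Omega_i\triangle P_i)$ arbitrarily small.

By (H3), $E$ is therefore a strong $L^2$ limit of realizable operators $T_j$ of the form $\prod_ie^{tL_{\Omega_i}}$. Then $S_\tau T_j\to S_\tau E$ strongly on $C(M)$. So $S_\tau E$ is realizable, and (1) applies.

*Proof in the symplectic case, $\dim M=2$.* By the normal form of Section 3, the action is free. So we may take $M=\mathbb T^2$, with a constant area form and $R_t(\theta,I)=(\theta+t,I)$.

Write $P_i=\mathbb T\times J_i$, and identify $J_i$ with $\mathbb T$ as a normalized measure space. Exchanging the two factors in each $P_i$ defines a measure-preserving automorphism $\gamma$ of $M$. It satisfies $\Pi_0((\Pi_0v)\circ\gamma)=Ev$ for every $v$.

Measure-preserving automorphisms of a square are limits in measure of compactly supported Hamiltonian diffeomorphisms (see [BG]). So there is $h\in G$ such that $\Pi_0((\Pi_0v)\circ h)$ is as close to $Ev$ in $L^2$ as we wish, for all $v=u\circ H$ with $u\in\mathcal F$.

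If $F_t(\theta,I)$ generates $h$, let $h_q$ be generated by $q^{-1}F_t(q\theta,I)$. This map lifts $h$ under $(\theta,I)\mapsto(q\theta,I)$ and satisfies the hypotheses of Lemma 2. In $\Pi_0(v\circ h_q)$ we may replace $v$ by its average under $R_{1/q}$, which tends uniformly to $\Pi_0v$. Hence
$$\Pi_0(v\circ h_q)\to\Pi_0((\Pi_0v)\circ h)$$
uniformly. Fix a large $q$, and apply (1) to the conjugacy $Hh_q$ and the operator $S_\tau$. Since $S_\tau:L^2\to C(M)$ is bounded, this gives the claim. $\square$

The contact case rests on a refinement of the contraction argument of [FH, HP]. Let $m_x$ denote the image of Lebesgue measure under $t\mapsto R_tx$.

**Lemma 7.** *Let $N$ be a closed connected contact manifold of dimension $r\ge3$ with a locally free circle action. Let $e_1,\dots,e_d\ge0$ be invariant continuous functions with sum $1$, and let $U_1,\dots,U_d$ be nonempty open sets. For every $\delta\in(0,1)$ there is $g\in\mathrm{Cont}_0(N)$ such that*
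$$m_x(g^{-1}U_l)\ge e_l(x)-(r+3)\delta\qquad\text{for all }x\text{ and }l.$$

*Proof.* Let $X$ generate the action. We first show that near every point there are coordinates $w_1,\dots,w_r$ with two properties.

(a) Each $dw_k(X)$ is nowhere zero.

(b) Every closed coordinate cube can be contracted into any neighbourhood of its centre by a contact isotopy supported in any given neighbourhood of the cube.

Start with Darboux coordinates centred at the point, with contact form $dz-y\cdot dx$. The field
$$V=(x-x_0)\cdot\partial_x+(y-y_0)\cdot\partial_y+\big(2(z-z_0)-y_0\cdot(x-x_0)\big)\partial_z$$
is a contact field. A linear change of coordinates close to the identity achieves (a) on a small chart. After shrinking the chart, for every centre $w^0$ we have $V=B(w-w^0)$, where $B$ is within $1/2$ of $\mathrm{diag}(1,\dots,1,2)$ in the $\ell^\infty$ operator norm. So the flow of $-V$ decreases $|w-w^0|_\infty$ exponentially. Cutting off its contact Hamiltonian gives (b).

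Cover $N$ by the interiors of finitely many closed cubes $Q_j$ in such charts. Take them so small that $|e_l-n_{jl}/D|<\delta$ on $Q_j$, for some integers $D\ge1$ and $n_{jl}\ge0$ with $\sum_ln_{jl}=D$.

By (a), every $\partial Q_j$ is null for every $m_x$. So the disjoint open sets $O_j=\operatorname{int}Q_j\setminus\bigcup_{i<j}Q_i$ have total $m_x$-measure $1$. By Dini's theorem, there are $\chi_j\in C_c^\infty(O_j,[0,1])$ such that $\sum_j\int\chi_j\,dm_x>1-\delta$ for all $x$.

In the $j$-th chart, take a cubical grid of mesh $\eta$ and keep the cells that meet $\operatorname{supp}\chi_j$. For small $\eta$ they lie in $O_j$. Label each cell according to its first index modulo $D$, assigning $n_{jl}$ residues to the label $l$. Then shrink each cell about its centre by the factor $1-\delta$. The resulting closed cubes are pairwise disjoint.

For a periodic step function $\psi$ with mean $\bar\psi$, property (a) and integration by parts along the orbit give
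$$\int\chi_j\,\psi(w_k/\eta)\,dm_x=\bar\psi\int\chi_j\,dm_x+O(\eta),$$
uniformly in $x$. Apply this to the indicator of a label, and to the indicators of the gaps in each of the $r$ directions. For small $\eta$, the cubes labelled $l$ then have total $m_x$-measure at least
$$\sum_j\Big(\frac{n_{jl}}D-r\delta\Big)\int\chi_j\,dm_x-\delta\ \ge\ e_l(x)-(r+3)\delta .$$

The group $\mathrm{Cont}_0(N)$ is transitive on tuples of distinct points of any given length [Bo]. Choose an element that sends the centre of each cube labelled $l$ into $U_l$. Precompose it with disjointly supported contractions from (b). The resulting map $g$ sends each cube labelled $l$ into $U_l$. $\square$

*Proof of Proposition 6 in the contact case.* Let the given model be $HR_\beta H^{-1}$. Choose $p/q$ close to $\beta$ with $q$ coprime to the orders of all stabilizers. Then $N=M/\langle R_{1/q}\rangle$ is a contact manifold with a locally free circle action.

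For $v=u\circ H$, let $\hat v\in C(N)$ be its average under $R_{1/q}$. We have
$$S_\tau Ev=\sum_i(S_\tau1_{P_i})\,\frac1{\mu(P_i)}\int_{P_i}\hat v\,d\mu .$$
Replace the integrals by Riemann sums. This approximates $S_\tau Ev$, uniformly for $u\in\mathcal F$, by $\sum_l\hat v(y_l)e_l$. Here the $y_l\in N$ are distinct and $(e_l)$ is an invariant continuous partition of unity.

Apply Lemma 7 to small disjoint neighbourhoods $U_l$ of the $y_l$, with a sufficiently small error. The numbers $m_x(g^{-1}U_l)$ sum to at most $1$, so they are uniformly close to $e_l(x)$. Hence $\Pi_0(\hat v\circ g)$ is within $\delta$ of $S_\tau Ev$.

Lift a contact isotopy from the identity to $g$. This gives $\tilde g\in\mathrm{Cont}_0(M)$ commuting with $R_{1/q}$, so $\Pi_0(v\circ\tilde g)=\Pi_0(\hat v\circ g)$. Put $H'=H\tilde g$. As irrational $\beta'$ tends to $p/q$, the models $H'R_{\beta'}H'^{-1}$ tend to $HR_{p/q}H^{-1}$, which is as close to the given model as we wish. $\square$

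## 6. Proof of Theorem B

In this section all functions are real. By Lazar and Lindenstrauss [LL], $K$ is an inverse limit of finite-dimensional simplices $\Delta_1\leftarrow\Delta_2\leftarrow\cdots$ under surjective affine maps.

Let $V_n$ be the space of affine functions on $K$ that factor through $\Delta_n$, with the sup norm. These spaces increase, and their union separates the points of $K$. An element of $V_n$ is specified by its values at the vertices of $\Delta_n$. By surjectivity, its maximum on $K$ is the largest of these values.

### Encoding the simplex by partitions

Let $(a^n_{ij})_i$ be the barycentric coordinates in $\Delta_n$ of the image of the $j$-th vertex of $\Delta_{n+1}$. Take a dense sequence $(k_r)_{r\geq 1}$ in $K$. The point $\sum2^{-r}k_r$ has positive barycentric coordinates $(b_i^n)_i$ in every $\Delta_n$, and these satisfy $b_i^n=\sum_ja^n_{ij}b_j^{n+1}$.

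Call an $R$-invariant Borel set *thick* if it meets every nonempty open set in positive measure. A thick set can be split into finitely many thick sets with any prescribed positive measures of the correct sum. Indeed, the measure on the orbit space is nonatomic. So inside the given set we can reserve, for each piece and each element of a countable base, a subset of positive measure in that element. These subsets can be taken pairwise disjoint and of arbitrarily small total measure. We then distribute the remainder.

By induction, we obtain partitions $(P_i^n)_i$ of $M$ into thick sets with
$$\mu(P_i^n)=b_i^n,\qquad \mu(P_i^n\cap P_j^{n+1})=a^n_{ij}\,b_j^{n+1}.$$

Define $\mathsf A_n:L^2\to V_n$ by taking the averages over the $P_i^n$ as vertex values. Define $\mathsf J_n:V_n\to L^2$ by taking the step function with the given vertex values. Then:

* $\mathsf J_n\mathsf A_n$ is the conditional expectation onto $(P^n_i)_i$;
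* $\mathsf A_n\Pi_0=\mathsf A_n$;
* $\mathsf A_{n+1}\mathsf J_n$ is the inclusion $V_n\subset V_{n+1}$.

### The induction

Fix a dense sequence $(u_n)$ in $C(M)$ that contains, for every element of a countable base, a nonzero nonnegative function supported in it. Fix a complete metric on $\mathrm{Diff}(M)$. Start with any model $f_1$ and any closed neighbourhood $\mathcal N_1$ of it. Put $\mathcal F_0=\emptyset$ and $\varepsilon_0=1$.

Suppose we have a model $f_n$ with conjugacy $H_n$, and a closed neighbourhood $\mathcal N_n$ of $f_n$. Define
$$\Lambda_n:C(M)\to V_n,\qquad \Lambda_nu=\mathsf A_n(u\circ H_n).$$
For each $k\in K$, the functional $u\mapsto\Lambda_nu(k)$ is an $f_n$-invariant probability measure of full support. The map $\Lambda_n$ is onto, because the measures $\mu|_{P_i^n}$ are linearly independent. We make the following choices in order.

1. Choose a compact set $\mathcal F_n\supset\mathcal F_{n-1}\cup\{u_n\}$ such that $\Lambda_n\mathcal F_n$ contains the unit ball of $V_n$.
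2. Choose $0<\varepsilon_n\le\varepsilon_{n-1}/2$. If $u_n\ge0$ and $u_n\neq0$, require also that $4\varepsilon_n<\min_K\Lambda_nu_n$.
3. Choose $\tau>0$ so small that $\|\mathsf A_{n+1}S_\tau\mathsf J_nw-w\|<\varepsilon_n$ for all $w\in\Lambda_n\mathcal F_n$.
4. By Proposition 6, choose a model $f_{n+1}\in\operatorname{int}\mathcal N_n$ whose conjugacy satisfies
$$\|\Pi_0(u\circ H_{n+1})-S_\tau\mathsf J_n\Lambda_nu\|<\varepsilon_n\qquad(u\in\mathcal F_n).\tag{5}$$

Applying $\mathsf A_{n+1}$ to (5) gives
$$\|\Lambda_{n+1}u-\Lambda_nu\|<2\varepsilon_n\qquad(u\in\mathcal F_n).\tag{6}$$

A measure invariant under an irrational element of the action is invariant under the whole action. So (5) also implies that every $f_{n+1}$-invariant measure $\nu$ satisfies
$$\int u_i\,d\nu<\max_K\Lambda_nu_i+\varepsilon_n\qquad(i\le n).\tag{7}$$
The condition that (7) holds for all invariant measures is open in the map, by compactness of the space of probability measures. Choose a closed neighbourhood $\mathcal N_{n+1}\subset\mathcal N_n$ of $f_{n+1}$, of diameter less than $2^{-n}$, on which this condition holds. This completes the inductive step.

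### The limit

The maps $f_n$ converge to some $f\in\mathcal A\cap\bigcap_n\mathcal N_n$. The $\Lambda_n$ are contractions, so by (6) the limit $\Lambda u=\lim\Lambda_nu$ exists uniformly on $K$ for every $u\in C(M)$. Moreover,
$$\|\Lambda u-\Lambda_nu\|\le4\varepsilon_n\qquad(u\in\mathcal F_n).\tag{8}$$
Define measures $\nu_k$ by $\int u\,d\nu_k=\Lambda u(k)$. Each $\nu_k$ is a limit of $f_n$-invariant measures, so it is $f$-invariant. The map $k\mapsto\nu_k$ is continuous and affine.

*This map is injective.* By the choice of $\mathcal F_n$ and by (8), the closure of the range of $\Lambda$ contains every $V_n$. So the range separates the points of $K$.

*Its image contains every invariant measure.* Let $\nu$ be $f$-invariant. Passing to the limit in (7) gives $\int u\,d\nu\le\max_k\int u\,d\nu_k$ for all $u\in C(M)$. By the Hahn–Banach theorem, $\nu$ lies in the compact convex set $\{\nu_k:k\in K\}$.

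*The map $f$ is minimal.* By the choice of $\varepsilon_n$ and by (8), $\Lambda u_n>0$ on $K$ whenever $u_n$ is nonnegative and nonzero. So every invariant measure has full support. Every nonempty closed invariant set supports an invariant measure, and therefore equals $M$.

Thus $f$ is minimal and its set of invariant measures is affinely homeomorphic to $K$. Since $f_1$ and $\mathcal N_1$ were arbitrary, such maps are dense in $\mathcal A$. $\square$
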